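\documentclass[11pt]{article}

\title{Robustly aperiodic invariant sets of Reeb flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\op}{\operatorname}
\newcommand{\mc}{\mathcal}
\newcommand{\ba}{{\boldsymbol\alpha}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\maketitle

\begin{abstract}
We show that every contact manifold of sufficiently large dimension carries a $C^r$-open set of contact forms whose Reeb flows all have a nonempty isolated invariant set containing no periodic orbit. The same holds for Hamiltonian diffeomorphisms of every symplectic manifold of large dimension, including $\R^{2n}$. It follows that the $C^\infty$ version of Ma\~n\'e's ergodic closing lemma is false for Reeb flows. On suitable open manifolds, the $C^\infty$ closing lemma and the generic density theorem are false as well. The proof constructs a symplectic map which contains a rescaled copy of itself, and which corrects any small smooth perturbation in passing to the copy.
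\end{abstract}

\tableofcontents

\section{Introduction}

On a closed three-manifold, the periodic orbits of a Reeb vector field (``Reeb orbits'') reflect the rest of the dynamics remarkably well. Irie proved that for a $C^\infty$-generic contact form they are dense \cite{irie1} and equidistributed \cite{irie2}; see \cite{ai} for surface maps. Hutchings \cite{hutchings} showed that part of this persists without any perturbation: under a technical hypothesis, there are Reeb orbits crossing a given symplectic surface essentially as often as the average trajectory does. The proofs rest on a Weyl law in dimension three, and \cite[\S1.3]{hutchings} asks whether there is an analogue in higher dimensions.

Behind this is a more basic question: must recurrent trajectories of a Reeb flow be approximated by Reeb orbits, at least after a small perturbation? For $C^1$-small perturbations of dynamical systems, such statements hold in every dimension, by the closing lemma \cite{pugh,pr} and the ergodic closing lemma \cite{mane,wen,arnaud}. For smooth perturbations in higher dimensions there are positive results for special systems \cite{cdpt,cs,cst,xue}; see the survey \cite{iriesurvey}. Herman's Hamiltonian counterexample \cite{herman} depends on the irrationality of the cohomology class of the symplectic form, and it has been suggested that the smooth closing lemma should hold in the exact case \cite{chen}. Here we give a counterexample which is exact, local, and stable under perturbation.

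\subsection{Statement of the main result}

Let $\lambda$ be a contact form on a manifold $Y$. If $N\subset Y$ is compact, let $\op{Inv}(N,\lambda)$ denote the union of the Reeb trajectories that stay in $N$ for all time. This is an {\bf isolated invariant set\/} if it is contained in the interior of $N$.

\begin{theorem}
\label{thm:main}
There are integers $r_0$ and $d_0$ with the following property. Let $(Y,\xi)$ be any cooriented contact manifold of dimension at least $d_0$. Then there exist a contact form $\lambda_0$ for $\xi$, a compact set $N\subset Y$, and a $C^{r_0}$-neighborhood $\mc{U}$ of $\lambda_0$ in the space of contact forms, such that for every $\lambda\in\mc{U}$, the set $\op{Inv}(N,\lambda)$ is nonempty, is isolated, and contains no Reeb orbit.
\end{theorem}

\begin{theorem}
\label{thm:ham}
Every symplectic manifold of dimension at least $d_0$ has a Hamiltonian diffeomorphism $\phi_0$, supported in a Darboux ball, and a compact subset $N$, such that for every symplectomorphism sufficiently $C^{r_0}$-close to $\phi_0$, the maximal invariant subset of $N$ is nonempty, is isolated, and contains no periodic point.
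\end{theorem}

Call a point $x\in Y$ {\bf $C^r$-closable\/} for $\lambda$ if for every $\epsilon>0$, some contact form which is $\epsilon$-close to $\lambda$ in $C^r$ has a Reeb orbit within the $\epsilon$-neighborhood of the trajectory of $x$. This is weaker than the shadowing property in Ma\~n\'e's ergodic closing lemma, which for $C^1$-small perturbations holds almost everywhere for every invariant measure. Since a nonempty compact invariant set carries an ergodic measure, Theorem~\ref{thm:main} gives:

\begin{corollary}
\label{cor:ergodic}
For every $\lambda\in\mc{U}$, the Reeb flow has an ergodic invariant probability measure whose support contains no $C^r$-closable point, for any $r_0\le r\le\infty$. In particular, the smooth ergodic closing lemma fails on an open set of contact forms on every closed contact manifold of dimension at least $d_0$.
\end{corollary}

On an open manifold one can get rid of Reeb orbits altogether.

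\begin{corollary}
\label{cor:open}
In every odd dimension at least $d_0$, there are a noncompact contact manifold $(Y,\lambda_0)$ with complete Reeb flow, and a compact hypersurface $\Sigma$ transverse to the flow, such that every $\lambda$ in a Whitney $C^{r_0}$-neighborhood of $\lambda_0$ has a recurrent Reeb trajectory with compact closure crossing $\Sigma$ with positive frequency, but has no Reeb orbits.
\end{corollary}

\begin{remark}
Geiges--R\"ottgen--Zehmisch \cite{grz} constructed Reeb flows in dimension at least five with a compact invariant set and no Reeb orbits. Their invariant set is a torus with a linear flow, on which a small perturbation creates periodic orbits. The point of Theorem~\ref{thm:main} is that no small perturbation does so, whatever its support, and that the invariant set cannot be perturbed away either. For earlier obstructions to closing by perturbations with restricted support, see \cite{gutierrez}.
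\end{remark}

\begin{remark}
\label{rem:limits}
We do not disprove the generic density of Reeb orbits on closed manifolds, because a Reeb orbit could pass near $\op{Inv}(N,\lambda)$ and then return through $Y\setminus N$. Nor do we decide whether the inequality of \cite{hutchings}, which concerns the contact volume rather than a singular measure, holds in higher dimensions. The constants $r_0$ and $d_0$ are large, and we have not tried to estimate them.
\end{remark}

\subsection{Idea of the proof}

Using a horseshoe, we reduce to studying compositions of finitely many symplectic maps of $\R^{2n}$ along the paths in a finite graph. We think of the graph as a program. One run of the program takes a point $ha+\Lambda y$, where $a$ is an integer vector naming a vertex of the graph and $\Lambda\ll h\ll 1$, to a point $ha'+\Lambda g(y)$, where $g$ is the map attached to an edge from $a$ to $a'$. So the program simulates itself, with $y$ as the new phase variable. If every orbit is such a simulation, then a periodic orbit yields another periodic orbit of smaller period, and so there are none.

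To make this survive perturbation, we arrange that the simulated system is less perturbed than the original one. The first order effect of perturbing the maps by Hamiltonians $W_j$ is a sum $\sum_jW_j\circ\gamma_j$, where the $\gamma_j$ are the partial compositions. We insert long words equal to the identity, chosen so that this sum is almost constant, up to a change of coordinates, for every perturbation at once. The $\gamma_j$ have to be nonlinear, since a sum of convex functions is convex. We also have to show that every orbit follows the program, with no attractors available to force this. For that we use ``filters'', which do nothing near the origin and push other points far along a chosen axis.

Several of these ideas come from other subjects. Self-simulation is used by G\'acs \cite{gacs} for reliable cellular automata, and in \cite{drs} for aperiodic tilings. Cancelling an unknown Hamiltonian by conjugation is the principle of dynamical decoupling and dynamically corrected gates \cite{vk,kv}. Smooth maps that compute go back to Moore \cite{moore}, and were realized by Reeb flows in \cite{cmpp}. For renormalized compositions of polynomial symplectic maps, compare \cite{turaev}.

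\subsection{Questions for further research}

\begin{question}
Does Theorem~\ref{thm:main} hold in dimension five? What is the smallest possible $r_0$?
\end{question}

\begin{question}
In Corollary~\ref{cor:open}, can one take $Y=\R^{2n+1}$, with $\lambda_0$ standard outside a compact set?
\end{question}

\begin{question}
Can a robustly aperiodic invariant set of a Reeb flow have positive volume? This is related to both of the problems in Remark~\ref{rem:limits}.
\end{question}

\paragraph{The rest of the paper.}
In \S\ref{sec:reduction} we deduce the above results from Theorem~\ref{thm:scheme}, which concerns compositions along a graph. In \S\ref{sec:words} we prove some lemmas about polynomial symplectomorphisms. The program is defined in \S\ref{sec:program}, and in \S\ref{sec:correction} we show that it corrects errors. In \S\ref{sec:proof} we show that all orbits follow it, and prove Theorem~\ref{thm:scheme}.

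\section{Reduction to compositions along a graph}
\label{sec:reduction}

\begin{definition}
A {\bf scheme\/} is a finite directed graph, whose edges we call {\bf letters\/}, together with a polynomial symplectomorphism $g_\alpha$ of $\R^{2n}$ and a compact convex domain $\Omega_\alpha\subset\R^{2n}$ for each letter $\alpha$. Each $\Omega_\alpha$ has a chosen center, and $c\,\Omega_\alpha$ denotes its dilation about the center.

A {\bf system\/} is a family of $C^r$ symplectic embeddings $f_\ba:\Omega_{\alpha_0}\to\R^{2n}$, indexed by the bi-infinite paths $\ba=(\alpha_t)_{t\in\Z}$, such that for all $j\ge0$,
\begin{equation}
\label{eqn:memory}
\|f_\ba-f_{\ba'}\|_{C^0}\le 2^{-j}\quad\mbox{if $\alpha_t=\alpha'_t$ for $|t|\le j$.}
\end{equation}
An {\bf orbit\/} is a path $\ba$ with points $x_t\in\Omega_{\alpha_t}$ such that $x_{t+1}=f_{\op{shift}^t\ba}(x_t)$ for all $t\in\Z$.
\end{definition}

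\begin{theorem}
\label{thm:scheme}
There is an integer $r$ such that for every sufficiently large $n$, there is a scheme with the following property. If a system is sufficiently $C^r$-close to $(g_{\alpha_0})$, uniformly in $\ba$, then it has an orbit, it has no periodic orbit, and all of its orbits satisfy $x_t\in\frac12\Omega_{\alpha_t}$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:ham}, assuming Theorem~\ref{thm:scheme}]
We proceed in three steps.

{\em Step 1.\/} Choose distinct numbers $\xi_\alpha\in(0,1)$ and a small $\kappa>0$, and let $X_\alpha=[\xi_\alpha-2\kappa,\xi_\alpha+2\kappa]$. Whenever the letter $\alpha$ can follow the letter $\beta$, define
\[
F_0(s,t,x)=\left(\kappa^{-1}(s-\xi_\alpha),\,\xi_\alpha+\kappa t,\,g_\alpha(x)\right)\quad\mbox{on } X_\alpha\times X_\beta\times2\Omega_\alpha .
\]
This is a symplectic embedding of a disjoint union of convex sets in $\R^{2n+2}$. It therefore extends to a compactly supported Hamiltonian diffeomorphism. Let $Q$ be the union of the sets $X_\alpha\times X_\beta\times\frac34\Omega_\alpha$.

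{\em Step 2.\/} Let $F$ be symplectic and $C^{r+3}$-close to $F_0$. Using cutoffs, extend each branch of $F$ to a diffeomorphism of $\R^2\times\R^{2n}$ close to the product of the above affine hyperbolic map with a fixed compactly supported diffeomorphism of $\R^{2n}$. Take $\kappa$ small compared with the derivatives of the latter. The graph transform \cite{hps} then gives, for each path $\ba$, a map $\varphi_\ba:\R^{2n}\to\R^2$, which is $C^{r+2}$-close to a constant, whose graph consists of the points for which $(s,t)$ stays bounded under the branches prescribed by $\ba$. If two paths agree for $|t|\le j$, then the corresponding maps differ by $O(\kappa^{j/2})$ in $C^0$, and hence by $O(\kappa^{j/4})$ in $C^1$.

The symplectic form restricts to the graph as $\omega_0+\varphi_\ba^*(ds\wedge dt)$. Moser's method makes this standard by a diffeomorphism $C^{r+1}$-close to the identity, which in $C^0$ is a Lipschitz function of $\varphi_\ba\in C^1$. In these coordinates, the maps induced by $F$ between the graphs form a system which is $C^r$-close to $(g_{\alpha_0})$. Every orbit of $F$ in $Q$ gives an orbit of this system. Conversely, by Theorem~\ref{thm:scheme}, every orbit of the system gives an orbit of $F$ in the interior of $Q$. So the maximal invariant set of $F$ in $Q$ is nonempty, isolated, and aperiodic. Conjugating by a dilation to fit into a Darboux ball proves Theorem~\ref{thm:ham}.

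{\em Step 3.\/} Let $\mu$ be the standard Liouville form on a large ball $D\subset\R^{2n+2}$. For a suitable compactly supported function $H$ on $S^1\times D$ and a large constant $c$, the form $(c+H)dt+\mu$ is contact and has return map $F_0$. By Gray stability, its kernel is isomorphic to that of $dt+\mu$ on $S^1\times c^{-1/2}D$. For $c$ large this embeds in $(Y,\xi)$ as a neighborhood of a transverse circle \cite[\S2.5]{geiges}. Extend the contact form to all of $Y$, and let $N$ be the union of the trajectories from $Q$ to $F_0(Q)$. For a $C^{r+6}$-close contact form, the return map is, after another application of Moser's method, a symplectic map $C^{r+3}$-close to $F_0$. Step 2 applies equally well with $\frac34$ replaced by any nearby number, and Theorem~\ref{thm:main} follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:open}]
By \cite{wy}, the set $\op{Inv}(N,\lambda_0)$ has an isolating block $N'\subset N$. This is a compact manifold with corners, whose boundary consists of an entrance face and an exit face, both transverse to the flow. Remove the corners, attach the products of the open faces with $(-\infty,0]$ and $[0,\infty)$, and extend $\lambda_0$ invariantly along the new coordinate. The resulting Reeb flow is complete. For $\lambda$ close to $\lambda_0$, the new coordinate still increases along the flow, so any Reeb orbit would lie in $N'$. Also $\op{Inv}(N,\lambda)\subset\op{int}(N')$, by upper semicontinuity. Take $\Sigma$ to be a neighborhood of $\op{Inv}(N,\lambda_0)\cap D$ in $D$.
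\end{proof}

\section{Words in polynomial symplectomorphisms}
\label{sec:words}

\paragraph{Conventions.}
We will choose, in this order, a small absolute constant $\theta=2^{-k}$, large integers $n_0$, $r$, $n$, $m$, and a large power of two $T$. The letter $C$ denotes an {\em absolute\/} constant, which may change from line to line. The constants implicit in $O(\cdot)$ may depend on everything except $T$. Thus factors such as $O(1)$ and $(\log T)^{O(1)}$ can be absorbed into $T^C$. It is essential that the exponents $C$ do not depend on $n_0$, $r$, $n$, or $m$.

We regard $\R^{2n}$ as a product of {\bf planes\/} with coordinates $z_i=(q_i,p_i)$, and for a set $I$ of planes we write $z_I=(z_i)_{i\in I}$. The {\bf gates\/} are the following maps and their inverses:
\begin{itemize}
\item the unit translations in the coordinate directions;
\item for each plane and each pair of planes, finitely many generators of the corresponding group $\op{Sp}(2,\Z)$ or $\op{Sp}(4,\Z)$;
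\item the maps $L_i(q_i,p_i)=((1+\theta)q_i,(1+\theta)^{-1}p_i)$ and $S_i(q_i,p_i)=(q_i,p_i+q_i^2)$.
\end{itemize}
A {\bf word\/} is a finite sequence of gates. Its {\bf value\/} is their composition, its {\bf prefixes\/} are the partial compositions, and its {\bf support\/} is the set of planes involved. Write $S_i^s(q_i,p_i)=(q_i,p_i+sq_i^2)$.

\subsection{Small steps and filters}

\begin{lemma}
\label{lem:small}
If $\theta$ is sufficiently small, then:
\begin{description}
\item{(a)} For each power of two $t\in[T^{-1000},1]$, translation by $\pm t$ in a coordinate is the value of a word of length $O(T)$ supported in one plane. Its prefixes are affine, with linear part of norm at most $T^{1/10}$ and translation part of norm at most $4$.
\item{(b)} For some $s\in[\theta T^{-10},T^{-10}]$, the maps $S_i^{\pm s}$ are values of words of length $O(T)$ whose prefixes have the form $L_i^kS_i^a$, with $\|L_i^k\|\le T^{1/10}$ and $|a|\le T^{1/2}$.
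\end{description}
\end{lemma}

\begin{proof}
If $w$ is a translation by $t$ in $q_i$, then $L_iwL_i^{-1}w^{-1}$ is a translation by $\theta t$. Iterate this $j\le1000\log T/\log(1/\theta)$ times, and repeat the result at most $1/\theta$ times. The length is $O(2^j)$, the linear parts have norm at most $(1+\theta)^j$, and the translation parts are bounded by a geometric series. The coordinate $p_i$ is similar. For (b), use $L_i^{-1}S_i^tL_iS_i^{-t}=S_i^{((1+\theta)^3-1)t}$ in the same way.
\end{proof}

\begin{lemma}
\label{lem:filter}
Let $I$ be a set of planes, let $d\notin I$, let $\rho\in[T^{-80},1]$, and let $\Delta\in[T^{-80},T^5]$. There are a word of length at most $T^C$ supported in $I\cup\{d\}$, and a smooth map $F$, such that:
\begin{description}
\item{(a)} $F$ preserves $|z_i|$ for $i\ne d$, and moves $z_d$ by $O(\Delta)$. Suppose $|x|\le T^6$. If $|z_I|\ge\rho$, then $F$ moves $z_d$ by at least $\Delta$. If $|z_I|\le\rho/T$, then $F(x)=x+O(T^{-m})$.
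\item{(b)} Apply the word to a point with $|x|\le T^5$, making an error of at most $\eta\in[T^{-m},T^{-C}]$ at each gate. Then the result is within $T^C\eta$ of $F(x)$, and all intermediate points have norm at most $T^{11}$. They have norm at most $5$ if $|x|,|F(x)|\le T^{-1}$.
\item{(c)} On the complex region where $|x|\le T^{-1}$ and $|z_{I\cup\{d\}}|\le\rho/T$, the prefixes are bounded by $5$, and the value is $\op{id}+O(T^{-m})$.
\end{description}
\end{lemma}

We call this word a {\bf filter\/} on $I$, with {\bf radius\/} $\rho$, {\bf throw\/} $\Delta$, and {\bf dump\/} $d$.

\begin{proof}
Take $m'$ large compared with $m$. We proceed in three steps.

{\em Step 1.\/} Work in the planes $I\cup\{d\}$. The cubes of integral linear forms span the cubic Hamiltonians, and these generate all homogeneous Hamiltonians of higher degree under the Poisson bracket. So the $m'$-jets of the integral linear conjugates of the $S_i$ generate a Zariski dense subgroup of the unipotent group of symplectic $m'$-jets tangent to the identity. By Malcev's theory \cite[Ch.\ II]{raghunathan}, this subgroup contains a positive power of every rational element. Hence for some positive integer $M=O(1)$, a fixed word agrees to order $m'$ with the time one map of $\frac{M}{2}|z_I|^2|z_d|^2$.

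Conjugate this word by $x\mapsto sx$, with $s$ as in Lemma~\ref{lem:small}(b). This replaces each $S_i$ by $S_i^s$. We obtain a word which for $|x|\le T^6$ is within $O(T^{10-4m'})$ of the time one map $R$ of $\frac{s_0}{2}|z_I|^2|z_d|^2$, where $s_0=Ms^2$. Note that $R$ rotates $z_d$ by the angle $u=s_0|z_I|^2$.

{\em Step 2.\/} Let $N=\lceil 8/(s_0\rho^2)\rceil$ and
\[
f(u)=\sum_{k=1}^N(2-2\cos ku)^{m'}=\sum_jc_je^{iju}.
\]
The $c_j=c_{-j}$ are integers, and $\sum|c_j|=O(N)$. If $\rho\le|z_I|\le T^6$, then $8/N\le u\le1$, so $|\sum_k\cos ku|\le N/2$, and $f(u)\ge N$ by convexity. If $|z_I|\le\rho/T$, then $Nu=O(T^{-2})$, so $f(u)=O(NT^{-4m'})$.

Let $t_\delta$ be translation of $q_d$ by the largest power of two $\delta$ with $\delta N\le\min(\rho T^{-2},\Delta)$. Then $R^{-j}t_\delta R^j$ is the time one map of $\delta(p_d\cos ju\pm q_d\sin ju)$. The brackets of these Hamiltonians are functions of $u$, and so are central. Thus the product of the maps $(R^{-j}t_\delta R^j)^{c_j}$, followed by the same factors in reverse order, is the time one map of $2\delta f(u)p_d$. Repeat this $\lceil\Delta/(\delta N)\rceil$ times to define $F$. Then (a) holds. The filter is obtained by substituting the words for $R$ and $t_\delta$.

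{\em Step 3.\/} Before the substitution, each prefix is a power of $R$ composed with the time one map of a Hamiltonian which is affine in $z_d$, and whose coefficients are trigonometric polynomials in $u$ of degree and size at most $T^C$. So the prefixes and their inverses have Lipschitz constant at most $T^C$ in the relevant region. They preserve $|z_i|$ for $i\neq d$. Within one repetition $|z_d|$ changes by $O(\rho T^{-2})$, and all repetitions translate $z_d$ in the same direction. In the complex region in (c), all of the rotation angles are $O(T^{-1})$. These facts, together with Lemma~\ref{lem:small} and Step 1, give (b) and (c).
\end{proof}

\subsection{First order errors}

Replace each gate $g$ by $g\circ(\op{id}+X_{W_g})$, where $X_{W_g}$ is the Hamiltonian vector field of a small polynomial $W_g$. The perturbations of $g$ and $g^{-1}$ are unrelated. To first order, the value of a word $g_1,\ldots,g_k$ is then precomposed with the flow of its {\bf error\/}
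\begin{equation}
\label{eqn:error}
\sum_{j=1}^kW_{g_j}\circ g_{j-1}\circ\cdots\circ g_1.
\end{equation}
Hamiltonians are always taken modulo constants.

\begin{lemma}
\label{lem:rigid}
There are finitely many words with value the identity, each supported in at most three planes, such that if all of their errors vanish, then there is a polynomial vector field $V$, with $\mc{L}_V\omega_0$ a constant multiple of $\omega_0$, such that $X_{W_g}=g^*V-V$ for every gate $g$.
\end{lemma}

\begin{proof}
Extend $c(g)=X_{W_g}$ to words by $c(gh)=h^*c(g)+c(h)$. We use the relations $gg^{-1}=1$ and those mentioned below. We may subtract any coboundary $g^*V-V$.

The unit translations commute, so by the Poincar\'e lemma for finite differences of polynomials, we can assume that $c$ vanishes on them. A linear gate conjugates a power of each unit translation to a product of unit translations. So on a linear gate, $c$ is a constant vector. Let $\epsilon_i$ be $-1$ on plane $i$ and the identity on the others. These are commuting involutions, so after subtracting the coboundary of a constant vector we have $c(\epsilon_i)=0$. A linear gate with support $I$ commutes with $\epsilon_j$ for $j\notin I$ and with $\prod_{i\in I}\epsilon_i$. Hence $c$ vanishes on it.

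The gate $S_i$ conjugates each unit translation to an integral affine map, so $c(S_i)$ is constant. The relations $[S_i,\epsilon_j]=1$ for $j\neq i$ and $(\epsilon_iS_i)^2=1$ show that $c(S_i)=\beta\partial_{p_i}$. Finally, $L_iS_i^aL_i^{-1}=S_i^b$ for positive integers with $a=(1+\theta)^3b$. This gives $a\beta=(1+\theta)b\beta$, so $\beta=0$.

Thus the original $c$ is the coboundary of some $V$. Since each $c(g)$ is Hamiltonian, the two-form $\mc{L}_V\omega_0$ is invariant under all gates, and so is a constant multiple of $\omega_0$.
\end{proof}

Let $J_K$ denote the space of polynomials of degree at most $K$ modulo constants, and let $j_K$ denote the Taylor polynomial at the origin. Vectors {\bf positively span\/} a space if every element is a nonnegative combination of them. In finite dimensions, some finite subfamily then does so too, and this property is open.

\begin{lemma}
\label{lem:span}
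Let $\mc{E}_1,\ldots,\mc{E}_p$ be linear maps from a finite dimensional space $U$ to polynomials modulo constants, with no common kernel. Suppose that each monomial in their images involves at most $k$ planes. Then the maps $W\mapsto j_K(\mc{E}_a(W)\circ G)$, where $G$ ranges over the words supported in at most $k+K+1$ planes, positively span $\op{Hom}(U,J_K)$.
\end{lemma}

\begin{proof}
If not, some nonzero functional $\Phi$ is nonnegative on all of these maps. Let $\kappa$ be the highest degree on which $\Phi$ is nonzero. Fix an integer point $c$ supported in at most $k$ planes, a coordinate vector $v$, and a monomial $x^\beta$ of degree $\kappa$. Let $I$ be the set of planes involved in $c$, $v$, and $x^\beta$.

Consider $G(x)=c+AH^t(x)$ for $t\in\Z$, where $A$ is an integral symplectic matrix and $H=\op{id}+X+\cdots$ is a word, both supported in $I$, with $X$ homogeneous of degree $\kappa$. If $\kappa=1$ we take $H$ to be a transvection. Up to degree $\kappa$, the function $\mc{E}_a(W)\circ G$ is affine in $t$, with slope $d\mc{E}_a(W)(c)AX$. So $\Phi$ annihilates this slope.

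Using conjugates of $S_i$ and their commutators, the possible $X$ span all Hamiltonian vector fields of degree $\kappa$ on the planes $I$. The possible $A$ span all matrices on these planes. Hence $\Phi$ annihilates $W\mapsto\partial_v\mc{E}_a(W)(c)\,x^\beta$. The functionals $W\mapsto\partial_v\mc{E}_a(W)(c)$ span $U^*$, so $\Phi$ vanishes in degree $\kappa$, a contradiction.
\end{proof}

\begin{corollary}
\label{cor:frames}
There is a nonempty finite list of words $G$, possibly with repetitions, each supported in at most $2r+1$ planes, such that $\sum_Gj_r(E\circ G)=0$ for all $E\in J_r$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:span}, some positive combination of the maps $E\mapsto j_r(E\circ G)$ is zero. These maps are rational, so we can take the coefficients to be integers.
\end{proof}

We call the words in this list {\bf frames\/}.

\section{The program}
\label{sec:program}

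Fix the scales
\[
h=T^{-10},\qquad\sigma=T^{-20},\qquad\Lambda=T^{-60},
\]
and let $\ell=3r$. Reserve the following disjoint sets of planes, any others being spare:
\begin{itemize}
\item a set $\mc{A}$ of five planes, and a set $\mc{B}$ of $2\ell+4$ planes;
\item three planes $d'$, $d''$, $d_c$;
\item {\bf buffers\/} numbered $0,\ldots,\ell+1$, each consisting of $n_0$ {\bf storage\/} planes and $2n_0+1$ {\bf query\/} planes.
\end{itemize}
A buffer plane holds the {\bf counter\/} $k\in\Z$ when its $q$ coordinate is near $hk$.

\subsection{Instructions and blocks}

An {\bf instruction\/} is a gate, a {\bf sweep\/} $A_d$ with $d\in\mc{A}$, or the {\bf call\/}. Sweeps and calls have value the identity. Fix one sweep $A$. A {\bf phrase\/} is a sequence of instructions, beginning and ending with $A$, in which the stretch between any sweep $A_d$ and the next sweep is one of the following:
\begin{itemize}
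\item at most two gates, not involving the plane $d$;
\item a filter whose support does not contain $d$;
\item a single call.
\end{itemize}
We turn words into phrases by inserting sweeps, leaving filters intact.

At each point of the program, one plane $e\in\mc{B}$ is designated as {\bf pending\/}. There are three kinds of {\bf guards\/}, all made of filters with throw $T^5$.
\begin{itemize}
\item A {\bf fine guard\/} on $I$ is a filter on $I\cup\{e\}$ of radius $\Lambda T^{14}$. Its dump is another plane in $\mc{B}$, which becomes pending.
\item A {\bf medium guard\/} on $I$ is a filter on $I$ of radius $T^{-16}$, with dump $e'\in\mc{B}\setminus\{e\}$, followed by a fine guard on $\{e'\}$.
\item The {\bf coarse guard\/} is a sweep $A_d$; then a filter of radius $T^{-5}$ on all planes except $d$ and the dump $e'\in\mc{B}\setminus\{e\}$; then one sweep different from $A_d$; then a fine guard on $\{d,e'\}$.
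\end{itemize}

A {\bf command\/} is one of the following:
\begin{itemize}
\item a guard, or nothing;
\item a translation as in Lemma~\ref{lem:small}(a);
\item a rescaled gate $g^{(s)}(x)=sg(x/s)$ with $s\in\{\sigma,\Lambda\}$, which is a linear gate, a small translation, or $S_i^{\pm1}$ repeated $1/s$ times;
\item a {\bf payload filter\/}, meaning a filter with throw $\Lambda T^{15}$ and dump outside $\mc{B}$;
\item the sequence (call, $A$, $A$), repeated $T$ times.
\end{itemize}
Each command is placed in a {\bf block\/}, which is a phrase consisting of a {\bf corrector\/} followed by the command. Correctors are constructed in \S\ref{sec:correctors}. For now we need only that a corrector has length between $T$ and $T^C$, and consists of fine guards on the empty set, pairs of opposite small translations, and {\bf loops\/}. A loop is a phrase from a fixed finite list, with no calls or filters, with value the identity, and supported in fewer than $\ell$ planes.

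We insert fine guards on the empty set into the blocks, and choose their dumps, so that:
\begin{description}
\item{(P1)} No gate involves the pending plane, except inside a filter of which that plane is not the dump.
\item{(P2)} While a frame is in force (see below), the pending plane and all dumps lie outside its support.
\item{(P3)} Branches of the program merge with the same pending plane.
\end{description}
There is room for this by our choice of the size of $\mc{B}$.

\subsection{The graph}

To {\bf guess\/} an integer in $[0,T)$ means to pass through $\log_2T$ two-way branches, one for each binary digit. At the $j$th branch the program either does nothing, or performs specified translations proportional to $2^j$. To {\bf move\/} a counter, guess an integer $k$, subtracting $hk$ from the source and adding $hk$ to the target, and then apply a medium guard to the source. To {\bf erase\/} a counter, do the same with no target.

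The subroutine {\bf Check\/} starts and ends with all counters in buffer $1$. For each frame $G$ in turn, it does the following. It moves the counters to a buffer other than $0$ which is disjoint from the support of $G$, and applies $G^{(\sigma)}$ gate by gate. It then moves the counters to buffer $0$, performs the call command, moves the counters back, and undoes $G^{(\sigma)}$.

The program starts at a vertex called the {\bf hub\/}, where a vector $a\in[0,T)^{n_0}$ is expected in the storage planes of buffer $0$. It has four stages.

\begin{description}
\item{(1)} Apply the coarse guard. Apply a fine guard to each plane other than the storage planes of buffer $0$. Move $a$ to the first $n_0$ query planes of buffer $1$, using fine guards in place of medium guards.

\item{(2)} Guess a vector $a'$ into the next $n_0$ query planes. Branch according to a choice of instruction $\iota$, and put an integer code for $\iota$ in the last query plane. Run Check. Move $a'$ to the storage planes of buffer $1$, and erase $a$ and the code.

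\item{(3)} Execute $\iota$ as follows, and then return $a'$ to buffer $1$.
\begin{itemize}
\item If $\iota$ is a gate $g$, move $a'$ to a buffer disjoint from its support, and apply $g^{(\Lambda)}$.
\item If $\iota=A_d$, list the planes outside $\mc{B}\cup\{d',d''\}$ as $i_1,\ldots,i_{J-1}$. Let $d_1,\ldots,d_{J-1}$ alternate between $d'$ and $d''$, and let $d_J=d$. Put
\[
I_1=\{i_1\},\qquad I_j=\{i_j,d_{j-1}\}\quad(1<j<J),\qquad I_J=\mc{B}\cup\{d',d''\}.
\]
For $j=1,\ldots,J$: move $a'$ to a buffer disjoint from $I_j$, apply a payload filter on $I_j$ with radius $\Lambda T^4$ and dump $d_j$, and apply a fine guard on $\{d_j\}$.
\item If $\iota$ is the call, guess a vector $b$ into the query planes of buffer $1$, while translating the query planes of buffer $0$ by $-\Lambda hb$. Apply a payload filter on the latter planes with radius $\Lambda T^{-16}$ and dump $d_c$, and then a fine guard on $\{d_c\}$. Run Check. Erase $b$, while translating the query planes of buffer $0$ back by $\Lambda hb$.
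\end{itemize}

\item{(4)} Move $a'$ to buffer $0$, and return to the hub.
\end{description}

Writing out the blocks gives a directed graph, with one {\bf arc\/} for each occurrence of an instruction. Every cycle passes through the hub. There are $(\log T)^{O(1)}$ blocks, and so at most $T^C$ vertices. In \S\ref{sec:correctors} we will give the vertices distinct {\bf labels\/} in $\{0,\ldots,T-1\}^{n_0}$. The {\bf table\/} is the set of vectors $(a,a',\iota)\in\Z^{2n_0+1}$ for which there is an arc from $a$ to $a'$ with instruction $\iota$.

\subsection{The scheme and its ideal runs}

The letters of our scheme are the arcs, except that each call arc is replaced by parallel letters, one for each element $b$ of the table. The map $g_\alpha$ is the value of the instruction.

Let $B=O(1)$ be a large constant. If $\alpha$ is not a call, then $\Omega_\alpha$ is the ball of radius $B$ about the origin. If $\alpha$ is a call with parameter $b$, let $x_*$ denote the coordinates of the query planes of buffer $0$ and of the plane $d_c$, and let $x_\circ$ denote the others. We set
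\[
\Omega_\alpha=\{|x_*-hb|\le B\sigma,\ |x_\circ|\le B\},
\]
where $hb$ is placed in the $q$ coordinates of the query planes. Thus a call can only be passed if the query is in the table. On such a domain we use the {\bf normalized coordinates\/} $((x_*-hb)/\sigma,x_\circ)$ for Taylor polynomials and norms.

A letter $\alpha$ from $a$ to $a'$ determines a path $\pi(\alpha)$ from the hub to itself, in which $a$, $a'$, $\iota$, and $b$ are those of $\alpha$, all guesses are correct, and each call has the current query as its parameter. All of these paths begin with the same $T$ letters and end with the same $T$ letters. Put
\[
\psi_a(y)=ha+\Lambda y,
\]
where $ha$ lies in the storage planes of buffer $0$. The {\bf ideal run\/} applies the letters of $\pi(\alpha)$ to $\psi_a(y)$, except that at the end of each filter, the point is reset to where it was at the start of that filter. It ends at $\psi_{a'}(g_\alpha(y))$.

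We allow $y$ to range over the complexification of $T\Omega_\alpha$, with $y$ measured from the center. At the start of a block, the point is then an affine function of the binary digits, or {\bf bits\/}, of $a$, $a'$, and $b$, except for its dependence on $y$, which is polynomial. This formula makes sense for arbitrary values of the bits.

\begin{lemma}
\label{lem:ideal}
For each block there is a complex polydisc $\mc{P}$ about the origin, with radii in $[T^{-80},T^{-8}]$, such that:
\begin{description}
\item{(a)} The ideal run enters the block in $\mc{P}$ if the bits are $0$ or $1$, and in $T\mc{P}$ if they are complex numbers of modulus at most $T$.
\item{(b)} Starting from $T\mc{P}$, every filter in the block is entered in the region of Lemma~\ref{lem:filter}(c), and all intermediate points are $O(1)$.
\end{description}
If $B$ is large, then for real $y\in T\Omega_\alpha$, the ideal run meets each letter $\beta$ in $\frac14\Omega_\beta$.
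\end{lemma}

\begin{proof}
Take the radius to be $O(T^{-9})$ in planes which can hold a nonzero counter at that moment, $O(\sigma)$ in other planes in the support of a frame in force, and $O(\Lambda T^2)$ in the rest. At a payload filter no gate of stage (3) has been applied, so on its support we can take $O(\Lambda T)$, or $O(\Lambda T\sigma)$ if $\iota$ is the call. In each case, $T$ times these radii is smaller than $\rho/T$ for the filters concerned; for fine guards this uses (P2). The remaining claims follow from Lemmas~\ref{lem:small} and \ref{lem:filter}(c), and the finiteness of the lists of loops and frames.
\end{proof}

\section{Error correction}
\label{sec:correction}

Let $\mc{X}_0$ be the space of families $W=(W_\alpha)$ of elements of $J_r$, one for each letter. We need two more structured kinds of errors. Let $D=2r+2$.
\begin{itemize}
\item $\mc{X}_1$: for each call arc, $W_\alpha$ is given by a polynomial of degree at most $r+1$ in the bits of $b$.
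\item $\mc{X}_2$: for each instruction $\iota$, and each $b$ if $\iota$ is the call, $W_\alpha$ is given by a polynomial of degree at most $D$ in the bits of $(a,a')$.
\end{itemize}
In each case $|W|$ denotes the largest coefficient of any $W_\alpha$. For $\mc{X}_1$ and $\mc{X}_2$, the polynomials are part of the data, and the maximum is over all values $0,1$ of the bits. The error of a phrase is defined as in \eqref{eqn:error}, using the points of the ideal run.

\subsection{Labels and correctors}
\label{sec:correctors}

We first put errors $W\in\mc{X}_2$ into a normal form. Expand $W_\alpha$ in the characters $\chi_S=(-1)^{\sum_{i\in S}\op{bit}_i}$, where $S$ is a set of at most $D$ bits of $(a,a')$. An infinitesimal change of coordinates by vector fields $V_v$ at the vertices changes $X_{W_\alpha}$ by $V_v-g_\alpha^*V_{v'}$, if $\alpha$ goes from $v$ to $v'$.

All arcs entering a given vertex have the same instruction. So by such a change we can transfer the nonconstant terms of a non-call arc that involve only bits of $a'$ to the following arcs. This may double their degree in $x$. Next, let $\mc{Z}$ be the space of families $(W_\iota)$, indexed by the gates and sweeps, which vanish on sweeps and are coboundaries as in Lemma~\ref{lem:rigid}. Fix a complement $\mc{W}$ to $\mc{Z}$. Adding a single vector field $V$ at all vertices puts the constant term in $\mc{W}$. The errors of non-call arcs now have the {\bf normal form\/}
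\begin{equation}
\label{eqn:normal}
W_\alpha=\overline{W}_\iota+\sum_S\chi_S(a,a')W_{\tau,S},\qquad\overline{W}\in\mc{W},\quad W_{\tau,S}\in J_{2r}.
\end{equation}
Here each $S$ contains a bit of $a$, and the {\bf type\/} $\tau$ consists of $\iota$ and the preceding instruction. The errors of calls are still polynomials of degree at most $D$ in the bits of $(a,a')$, with values in $J_r$. The new coefficients and the $V_v$ depend linearly on $W$, and have size at most $(\log T)^{O(1)}|W|$.

\begin{proposition}
\label{prop:block}
If $n_0$ is sufficiently large, then the labels and correctors can be chosen so that for all $W\in\mc{X}_2$ in normal form:
\begin{description}
\item{(a)} In each block, the total error of the non-call arcs is within $T^{-300}|W|$ of a constant on $\mc{P}$.
\item{(b)} In each call command, every nontrivial character $\chi_S$ with $|S|\le D$ sums to zero over the $T$ call arcs.
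\end{description}
\end{proposition}

\begin{proof}
We proceed in four steps. The integer $K$ is an absolute constant to be chosen in Step 4; we take $r$ much larger than $K$.

{\em Step 1.\/} We explain how to average over labels. Write $T=2^\mu$, and identify labels with elements of $\F_2^{n_0\mu}$. Given a loop, choose a random linear map $\Phi_v:\F_2^\mu\to\F_2^{n_0\mu}$ for each of its vertices, using the same map at the two ends. A given nonempty set of coordinate functionals sums to zero with probability $1/T$. So we can assume that no such set of size at most $2D$ does, and that each $\Phi_v$ is injective even after deleting one coordinate.

Now suppose the loop is run $T$ times, indexed by $w\in\F_2^\mu$, with the vertex $v$ labeled by $\Phi_v(w)+c_v$. We call these $T$ labels a {\bf class\/}. Then all of the terms in \eqref{eqn:normal} other than $\overline{W}$ sum to zero.

We can also {\bf mark\/} one arc away from the ends, and one set $S$ for that arc. To do so, replace one functional in $S$ at the source of the arc by the sum of the others. Then exactly one more term survives, namely $\pm TW_{\tau,S}$ at the marked arc, and we can prescribe the sign by one parity condition on $c_v$. (If $S$ involves only the source, there is no corresponding term on the preceding arc, by the normal form.)

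In a call command, we use unmarked classes for the source of each call, its target, and the next vertex. This gives (b). It also cancels the terms in \eqref{eqn:normal} whose type begins with a call, so we may disregard those types.

{\em Step 2.\/} Let $U$ be the space of all remaining coefficients in \eqref{eqn:normal}. For a loop, possibly with a marking and a sign, let $v_\nu\in\op{Hom}(U,J_{K+1})$ be the $(K+1)$-jet of its error, averaged over classes as in Step 1. We claim that there is a list of $(\log T)^{O(1)}$ such $v_\nu$, using $O(1)$ different loops, such that every $v\in\op{Hom}(U,J_{K+1})$ is a nonnegative combination of them with coefficients at most $(\log T)^{O(1)}|v|$.

Consider the words in Lemma~\ref{lem:rigid}, made into phrases, together with the phrases $A$ and $AA_dA$. Their errors have no common kernel on $\mc{W}$. If $w$ is one of them and $G$ is a word, then the phrase ``$G$, then $w$ repeated $k$ times, then $G^{-1}$'' has error $kE_w\circ G+O(1)$, where $E_w$ is the error of $w$. So by Lemma~\ref{lem:span}, finitely many unmarked loops positively span $\op{Hom}(\mc{W},J_{K+1})$.

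Likewise, each type $\tau$ occurs in a phrase with value the identity supported in at most four planes. By Lemma~\ref{lem:span}, finitely many conjugates of this phrase, marked with $S$, give a positively spanning set of maps on the coefficient $W_{\tau,S}$. To represent $v$, first match its components on each $W_{\tau,S}$, and then its component on $\mc{W}$. All of these loops are supported in at most $2r+K+10<\ell$ planes. This proves the claim.

{\em Step 3.\/} Let $t=T^{-400}$. For each $\nu$, with loop $w_\nu$, the corrector contains the following:
\begin{itemize}
\item a fine guard, to move the pending plane out of the way;
\item $T$ runs of $w_\nu$ repeated $y_\nu$ times;
\item translation of $q_1$ by $t$;
\item $T$ runs of $w_\nu$ repeated $y'_\nu$ times;
\item translation of $q_1$ by $-t$.
\end{itemize}
Successive runs are joined by extra sweeps. Each of the $y_\nu+y'_\nu$ copies of $w_\nu$ is labeled by classes as in Step 1, with its own constants $c_v$.

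First label the ends of the runs and all vertices outside the runs, in all blocks. This does not involve the positive integers $y_\nu,y'_\nu$, which we choose next. Then label the rest. Since there will be at most $T^C$ vertices, and $T^{n_0}$ labels are available, we can choose the $c_v$ one at a time so that all labels are distinct and the parity conditions hold.

{\em Step 4.\/} We choose $y_\nu$ and $y'_\nu$. Regard errors as linear functions of $W$. The error of the guards and the command is holomorphic and at most $T^C$ on $T\mc{P}$, by Lemma~\ref{lem:ideal}. So on $\mc{P}$ it is within $T^{-301}$ of its Taylor polynomial of some absolute degree $K_0$, whose coefficients are at most $T^{C+80K_0}$. The error of the translations by $\pm t$ and the extra sweeps is at most $T^2$ on the complex ball of radius $T^{-1/10}$. Take $K\ge K_0$, and let $E$ be the sum of the above Taylor polynomial and the $K$-jet of the latter error. Then $|E|\le T^{C_1+K/10}$, where $C_1$ is absolute and independent of $K$, and $E$ does not depend on $y_\nu$ or $y'_\nu$.

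With $k_\nu=y_\nu+y'_\nu$, the $K$-jet that we want to cancel is
\[
E+T\sum_\nu k_\nu j_Kv_\nu+Tt\sum_\nu y'_\nu\,\partial_{q_1}v_\nu+O\Big(Tt^2\sum_\nu y'_\nu\Big).
\]
By Step 2 and rounding, we can choose integers $k_\nu$ with $2T^{403}\le k_\nu\le T^{C_1+K/10+404}$ so that the first two terms sum to at most $T^2$. The map $\partial_{q_1}:J_{K+1}\to J_K$ is surjective. So by Step 2 again, we can choose integers $1\le y'_\nu\le T^{403}$ so that the whole expression is at most $T^{-390}$. The terms of degree greater than $K$ in the errors of the loops, translations, and extra sweeps contribute at most $T^{C_1+K/10+406-7(K+1)}$ on $\mc{P}$. For $K$ a sufficiently large absolute constant, (a) follows.
\end{proof}

\subsection{The linearized renormalization}

Given errors $W$ and a letter $\alpha$, let $H_\alpha(y)$ be $\Lambda^{-2}$ times the total error along $\pi(\alpha)$, as a function of the initial point $\psi_a(y)$. By Lemma~\ref{lem:ideal}, this is holomorphic and at most $T^C|W|$ on the complexification of $T\Omega_\alpha$. Define $\mc{L}W\in\mc{X}_0$ by taking the degree $r$ Taylor polynomials of the $H_\alpha$ at the centers of the domains.

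\begin{proposition}
\label{prop:linear}
Up to an element of $\mc{X}_0$ of size at most $T^{C-r}|W|$:
\begin{description}
\item{(a)} If $W\in\mc{X}_0$, then $\mc{L}W$ is a sum of elements of $\mc{X}_1$ and $\mc{X}_2$ of size at most $T^C|W|$.
\item{(b)} If $W\in\mc{X}_1$, then $\mc{L}W$ is an element of $\mc{X}_2$ of size at most $T^C|W|$.
\item{(c)} If $W\in\mc{X}_2$ is in normal form, then $\mc{L}W$ is an element of $\mc{X}_2$ of size at most $T^{-100}|W|$.
\end{description}
\end{proposition}

\begin{proof}
Fix the instruction $\iota$ of $\alpha$. A block on the branch for $\iota$ belongs to $\pi(\alpha)$ either always, or according to the value of one bit of $(a,a',b)$. By Lemma~\ref{lem:ideal}, the contribution of its non-call arcs is holomorphic in the bits, and at most $T^C|W|$ when they have modulus at most $T$. So up to $T^{C-r}|W|$, this contribution is a polynomial of degree at most $r$ in the bits. Thus the non-call arcs contribute a polynomial of degree at most $r+1$, which lies in $\mc{X}_2$.

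The same argument applies to a call if its Hamiltonian is held fixed; but this Hamiltonian depends on the query. In stage (2) the query is $(a,a',\iota)$. These calls therefore contribute a term which is arbitrary in $(a,a')$ and of degree at most $r$ in the bits of $b$, and so lies in $\mc{X}_1$. In stage (3) the query is $b$. These calls contribute a term which is arbitrary in $b$ and of degree at most $r$ in the bits of $a'$, and so lies in $\mc{X}_2$. This proves (a). If $W\in\mc{X}_1$, then the dependence on the query has degree at most $r+1$, so all terms have degree at most $D$. This proves (b).

For (c), by Proposition~\ref{prop:block}(a) the non-call arcs contribute at most $T^{-170}|W|$, modulo constants, for all values $0,1$ of the bits. It remains to consider the calls in one run of Check. By Proposition~\ref{prop:block}(b), the $T$ Hamiltonians in each call command add up to a polynomial which depends on the query but not on the frame. Moreover, at every call the counters are in the same place, namely buffer $0$. So the total contribution has the form
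\[
\Lambda^{-2}\sum_GE\big(G(\Lambda\tilde y/\sigma)\big),
\]
where $E\in J_r$ has size at most $T^C|W|$, and $\tilde y=O(T)$. By Corollary~\ref{cor:frames}, this is within $T^{C-r}|W|$ of a constant.
\end{proof}

\subsection{Renormalization of systems}

Write a system as $f_\ba=g_{\alpha_0}\circ(\op{id}+u_\ba)$. Consider decompositions
\[
u_\ba=X_{W^0_{\alpha_0}+W^1_{\alpha_0}+W^2_{\alpha_0}}+R_\ba,\qquad W^i\in\mc{X}_i,
\]
and define $\|f\|$ to be the infimum of
\[
|W^2|+T^c|W^1|+T^{2c}|W^0|+T^{3c}\sup_\ba\|R_\ba\|_{C^r}.
\]
Here $c$ is a large absolute constant, and we take $r$ large compared with $c$. Every system which is sufficiently $C^r$-close to $(g_{\alpha_0})$ has $\|f\|<\epsilon$, where $\epsilon=T^{-m/2}$.

Suppose that $\|f\|<\epsilon$, and fix a decomposition for which the above sum is less than $\epsilon$. Let $\phi$ be the time one flow of the vector field at the hub that is used to put $W^2$ in normal form. It is conformally symplectic, and within $T^C\epsilon$ of the identity near the origin. Given a path $\ba$, concatenate the paths $\pi(\alpha_t)$, and let $\mc{F}_\ba$ be the composition of the maps of the system along the segment $\pi(\alpha_0)$. If $\alpha_0$ goes from $a$ to $a'$, define
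\begin{equation}
\label{eqn:renorm}
f'_\ba=\psi_{a'}^{-1}\circ\phi^{-1}\circ\mc{F}_\ba\circ\phi\circ\psi_a.
\end{equation}

\begin{proposition}
\label{prop:renorm}
Formula \eqref{eqn:renorm} defines a system with $\|f'\|<\epsilon$. For $y\in\Omega_{\alpha_0}$, the composition meets each letter $\beta$ in $\frac12\Omega_\beta$.
\end{proposition}

\begin{proof}
We proceed in three steps. Write $\mathsf{r}=\sup\|R_\ba\|_{C^r}$.

{\em Step 1.\/} Work on $\frac{T}{2}\Omega_{\alpha_0}$, with the norm $\|u\|_T=\max_{|\beta|\le r}T^{|\beta|}\sup|\partial^\beta u|$. Let $x_j(y)$ be the points of the ideal run. These maps are holomorphic and bounded on a domain twice as large, so $\|x_j\|_T=O(1)$. They are conformally symplectic, so $\|(Dx_j)^{-1}\|_T\le T^C$.

Write the actual points as $x_j(y+\delta_j(y))$. Then $\delta_{j+1}=\delta_j+\tilde u_j\circ(\op{id}+\delta_j)$, where $\tilde u_j$ is the pullback by $x_j$ of the perturbation of the $j$th letter, up to a quadratic term, and up to $T^{C-m}$ at the end of a filter. The part of $\tilde u_j$ coming from $R$ has norm at most $T^C\mathsf{r}$, even after composing with $\op{id}+\delta_j$. The part coming from the $W^i$ is holomorphic, so this composition changes it only by a quadratic term. In particular, $\|\delta_j\|_T\le T^C\epsilon$, and the second assertion follows from Lemma~\ref{lem:ideal}.

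The changes of coordinates that put $W^2$ in normal form telescope along the path, leaving only those at the hub, which are accounted for by $\phi$. Hence $f'_\ba=g_{\alpha_0}\circ(\op{id}+u'_\ba)$, with
\[
u'_\ba=X_{H_{\alpha_0}}+R'_\ba,\qquad\|R'_\ba\|_T\le T^C(\mathsf{r}+\epsilon^2+T^{-m}),
\]
where $H$ is computed from $W^0$, $W^1$, and the normal form of $W^2$.

{\em Step 2.\/} The map $f'_\ba$ is symplectic, since the conformal factors in \eqref{eqn:renorm} cancel. Suppose that two paths agree for $|t|\le j$. Since all $\pi(\alpha)$ share their first and last $T$ letters, \eqref{eqn:memory} shows that the corresponding maps $f'$ differ by at most $T^C2^{-T-j}$. So $f'$ satisfies \eqref{eqn:memory}. By interpolation, the Taylor polynomial of degree $r-1$ of $u'_\ba$ depends only on $\alpha_0$, up to $T^{-m}$.

{\em Step 3.\/} On the smaller domain $\Omega_{\alpha_0}$, the map $u'_\ba$ differs in $C^r$ from this Taylor polynomial by $O(T^{-r})\|u'_\ba\|_T$. Since $\op{id}+u'_\ba$ is symplectic, the Taylor polynomial of $R'_\ba$ is Hamiltonian up to $T^C\epsilon^2$; we put it in $\mc{X}_0$. Proposition~\ref{prop:linear} now gives a decomposition of $u'$ whose four parts are bounded respectively by
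\[
T^{-100}|W^2|+T^C(|W^1|+|W^0|),\qquad T^C|W^0|,\qquad T^C\mathsf{r}+T^{C-r}\epsilon,\qquad T^{C-r}\epsilon,
\]
up to $T^C(\epsilon^2+T^{-m})$. Choosing $c$, then $r$, then $m$ sufficiently large, we obtain $\|f'\|\le\epsilon/2+T^{3c+C}(\epsilon^2+T^{-m})<\epsilon$.
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

We still need to show that an orbit of $f$ gives an orbit of $f'$. The difficulty is that the rescaled points are not known a priori to lie in the domains $\Omega_\alpha$. So we work with a weaker notion.

\begin{definition}
A {\bf rough orbit\/} with error $\eta$ is a bi-infinite path $\ba$ with points $x_t\in\R^{2n}$ satisfying the following.
\begin{description}
\item{(R1)} At a gate $g$, we have $|x_{t+1}-g(x_t)|\le\eta$.
\item{(R2)} At a sweep $A_d$, we have $|x_{t+1}|\le T^{9/2}$, and $|z_i(x_t)|\le T^{9/2}$ for $i\in\mc{B}$. For $i\in\mc{B}\cup\mc{A}\setminus\{d\}$, the norm $|z_i|$ changes by at most $\eta$. If $|x_t|\le T$, then $|x_{t+1}-x_t|\le\eta$.
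\item{(R3)} At a call with parameter $b$, the query planes of buffer $0$ are within $T^{-15}$ of $hb$, and $z_\mc{B}$ changes by at most $\eta$. If $x_t\in\Omega_{\alpha_t}$, then $|x_{t+1}-x_t|\le\eta$.
\end{description}
\end{definition}

An orbit of a system with $\|f\|<\epsilon$ is a rough orbit with error $T^C\epsilon$.

\subsection{Rough orbits follow the program}

\begin{proposition}
\label{prop:follow}
Consider a rough orbit with error $\eta\in[T^{-m},T^{-m/4}]$. Then:
\begin{description}
\item{(a)} We have $x_t\in\frac12\Omega_{\alpha_t}$ for all $t$.
\item{(b)} The path is the concatenation of the paths $\pi(\beta_s)$, for a bi-infinite path $(\beta_s)$.
\item{(c)} Write the point at the start of $\pi(\beta_s)$ as $\psi_a(y_s)$, where $a$ is the source of $\beta_s$. Then $(\beta_s,y_s)$ is a rough orbit with error $T^C\eta$.
\end{description}
\end{proposition}

\begin{proof}
We proceed in six steps. A pass from the hub to itself has at most $T^C$ letters, and all of the maps used below have Lipschitz constant at most $T^C$. We therefore suppress errors of size $T^C\eta$, which are negligible compared with all of our scales. By (R1), (R2), and Lemma~\ref{lem:filter}(b), every filter acts as the corresponding map $F$.

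{\em Step 1.\/} We bound the dumps. Each filter in a guard lies between two sweeps, so by (R2) its dump moves by at most $2T^{9/2}$. This is less than its throw. Hence, by Lemma~\ref{lem:filter}(a), whenever such a filter on $I$ of radius $\rho$ is entered, we have $|z_I|\le\rho$.

After a filter in a guard, the norm of its dump is unchanged until the next fine guard. This follows from (P1), (R1)--(R3), and Lemma~\ref{lem:filter}(a). That fine guard includes the dump among the planes that it tests. So after every filter in a guard, the dump has norm at most $\Lambda T^{14}$.

{\em Step 2.\/} After the coarse guard, $|x|=O(T^{-5})$. Indeed, after its first filter, all planes except $d$ and $e'$ have norm at most $T^{-5}$. The following sweep is not $A_d$, so it preserves $|z_d|$ and $|z_{e'}|$, which are then bounded by the fine guard. Hence this sweep is entered at a small point, and acts as the identity. The dump of the fine guard is small by Step 1.

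Now suppose that a block is entered with $|x|=O(T^{-5})$. By Step 1, guards do not increase this bound. The loops and translations keep the point of size $O(1)$, so by (R2) the sweeps act as the identity. Thus the corrector acts only through its fine guards. By Lemma~\ref{lem:filter}(b), all points met in the corrector, and in a command which is a guard or a translation, lie in the ball of radius $B/2$.

{\em Step 3.\/} Stage (1) consists only of guards and translations of total size $O(T^{-9})$, so Step 2 applies throughout it. Every plane is tested by a fine guard. Afterwards, its norm changes only if it receives a counter, or serves as a dump and so is bounded by Step 1. Hence at the end of stage (1), the point is the guessed vector $ha$, in buffer $1$, plus a {\bf payload\/} of size $O(\Lambda T^{14})$.

We now follow the rest of the pass by induction on the blocks. The point always consists of integer counters plus a payload, and the payload is $O(\sigma)$ while a frame is in force. By Step 1, the medium guard after a move or an erasure forces the source counter to be zero, because $\sigma\ll T^{-16}\ll h$. So the guess is correct, and then the medium filter acts as the identity, since $\sigma\ll T^{-17}$. At a call, (R3) forces the parameter to equal the query. The point then lies in half of the domain of the call, and the call acts as the identity. By (P2), the fine guards commute with the frame in force. So Check affects the payload only through fine guards.

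A payload filter changes the payload by $O(\Lambda T^{15})$. Its dump has norm $O(\Lambda T^{14})$ before, and the subsequent fine guard gives the same bound after. As its throw is $\Lambda T^{15}$, we conclude that
\begin{equation}
\label{eqn:payload}
\mbox{each payload filter is entered with $|z_I|$ at most its radius.}
\end{equation}
A rescaled gate in stage (3) leaves a payload of size $O(\Lambda T^{28})$.

So the pass ends at $ha'+O(\Lambda T^{28})$. On the next pass, the coarse filter therefore acts as the identity, and the vector guessed in stage (1) must be $a'$. Check shows that $(a,a',\iota)$ is in the table, and that $b$ is too if $\iota$ is the call. Since every pass is preceded by another one, this proves (a) and (b).

{\em Step 4.\/} To prove (c), divide the payload by $\Lambda$, and call it $y$. By Step 3, a pass acts on $y$ by the gate or payload filters of stage (3), interspersed with fine guards. For a call, the payload filter is centered at $hb$. The fine guards preserve $|z_i|$ for $i\notin\mc{B}$, and
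\begin{equation}
\label{eqn:idle}
\mbox{they act as the identity when $|y|\le T^{13}$.}
\end{equation}

Suppose that $\beta_s$ is a sweep $A_d$. By \eqref{eqn:payload}, each plane $i_j$ has norm at most $T^4$ when the $j$th payload filter is entered. Unless $i_j=d$, this norm is constant throughout the pass, while $|z_d|$ is constant until the last payload filter. For $j<J$, the dump $d_j$ is tested by the next payload filter, so it has norm at most $T^4$ just after the $j$th. Just after the last payload filter, all planes other than $d$ have norm at most $T^4$.

{\em Step 5.\/} We claim that at that moment $|z_d|\le T^4$ as well. This is where we use the definition of a phrase. The letters between $\beta_s$ and the next sweep are gates not involving $d$, or a call, whose payload filter does not involve $d$. So $|z_d|$ is unchanged until the pass for the next sweep, where it is at most $T^4$ by Step 4. Similarly, after the payload filter for a call, $|z_{d_c}|$ is unchanged until the next sweep, and so is at most $T^4$.

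{\em Step 6.\/} By Step 5 and \eqref{eqn:idle}, we have $|y_{s+1}|=O(T^4)$ whenever $\beta_s$ is a sweep. If the following stretch consists of at most two gates, or of a filter, then by induction along it, using Lemma~\ref{lem:filter}(b), we have $|y|\le T^{11}$. So by \eqref{eqn:idle} the fine guards do nothing, and (R1) holds. If the stretch is a call, then $|y|=O(T^4)$ throughout the pass, and (R3) follows from \eqref{eqn:payload} and Lemma~\ref{lem:filter}(a).

Consequently, the pass for each sweep starts with $|y|\le T^{11}$. By Steps 4 and 5, all of its dumps end up with norm at most $T^4$, so again the fine guards do nothing. Thus the pass preserves $|z_i|$ for $i\notin\{d,d',d''\}$, and the planes in $\mc{B}$ have norm at most $T^4$, by \eqref{eqn:payload} for the last payload filter. If $|y|\le T$, then all of the payload filters act as the identity. This proves (R2).
\end{proof}

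\subsection{Proof of Theorem~\ref{thm:scheme}}

Let $f$ be a system with $\|f\|<\epsilon$. By Proposition~\ref{prop:renorm}, we can renormalize it repeatedly to obtain systems $f^{(0)}=f,f^{(1)},f^{(2)},\ldots$, all with $\|f^{(k)}\|<\epsilon$.

By Proposition~\ref{prop:follow}(a), every orbit of $f$ satisfies $x_t\in\frac12\Omega_{\alpha_t}$.

Next we show that an orbit exists. By Proposition~\ref{prop:renorm}, one step of $f^{(k+1)}$ starting in its domain gives at least $T$ consecutive steps of $f^{(k)}$, each starting in its domain. So $f$ has finite orbit segments of arbitrarily large length. By \eqref{eqn:memory} and compactness, it has a bi-infinite orbit.

Finally, consider any orbit of $f^{(k)}$. By Proposition~\ref{prop:follow}(b), its path is the concatenation of paths $\pi(\beta_s)$. Write its point at the start of $\pi(\beta_s)$ as $\phi(\psi_a(y_s))$, with $\phi$ as in \eqref{eqn:renorm}. Since $\phi$ is within $T^C\epsilon$ of the identity, the proof of Proposition~\ref{prop:follow}(c) shows that $(\beta_s,y_s)$ is a rough orbit with error $T^C\epsilon\le T^{-m/4}$. Applying Proposition~\ref{prop:follow}(a) to this rough orbit gives $y_s\in\frac12\Omega_{\beta_s}$. So by \eqref{eqn:renorm}, it is an orbit of $f^{(k+1)}$.

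If the orbit of $f^{(k)}$ is periodic, then so is this orbit of $f^{(k+1)}$, and the period is smaller by a factor of at least $T$. This cannot continue forever. Hence $f$ has no periodic orbit. \qed

\end{document}
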